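\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.75in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Finite-Density Diffusion-Limited Aggregation:\\
Sum Rule and Compactness at Every Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that Diffusion-Limited Aggregation (DLA) fed by a lattice gas of any concentration $\rho>0$ leaves an aggregate of positive density. Its mass-radius dimension is therefore exactly $d$, in every dimension $d\ge2$. In the plane the mass within a large radius $r$ is at least $c\rho r^2$, with $c$ an absolute constant. The exponent $D_f\approx1.87$ recently reported for dense walkers thus cannot be the asymptotic dimension of this model at any concentration. The proof rests on an exact sum rule that links the positions and attachment times of the deposited particles. The rule also shows that the radially averaged density is asymptotically at least $\rho$, and that the density converges to $\rho$ if and only if growth is faster than diffusive. It bounds the crossover length by the scale $\rho^{-1/(d-D_f)}$ predicted in the 1980s. We further show that the aggregate has positive density in every sufficiently wide cone, and that every walker is eventually captured.
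\end{abstract}

\section{Introduction}

Growth fed by diffusion is unstable, because protrusions collect material before it can reach the regions behind them. In the Witten--Sander model of Diffusion-Limited Aggregation (DLA)~\cite{WS}, walkers arrive one at a time, and planar simulations give a fractal dimension $D_f\approx1.71$. A physical deposit grows instead from a gas of concentration $\rho>0$ whose particles all move at once~\cite{RM}. Herho et al.~\cite{Herho} recently simulated this situation on a $512\times512$ torus. They fitted $D_f\approx1.71$ at $\rho\approx0.038$ and $D_f\approx1.87$ at $\rho\approx0.095$. They read the second value as a changed, still fractal, universality class on the way to compact growth, and left the theory of the transition open. Earlier simulations and scaling arguments~\cite{WM,Voss,US} suggest a different picture, in which the deposit is fractal up to a length $\xi\sim\rho^{-1/(d-D_f)}$ and uniform beyond it, however small $\rho$ may be.

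Rigorous work on the geometry for $d\ge2$ has required large concentrations. Sidoravicius and Stauffer~\cite{SS} proved that, for $\rho$ close to one, the aggregate encloses a linearly growing ball with positive probability. They described small $\rho$ as far from reach. Linear growth of the radius is also known for models with independent walkers above a threshold density~\cite{Sly,PWZ}. The pool model~\cite{CPZ} treats all densities, but prescribes a circular aggregate. For Witten--Sander DLA, Kesten~\cite{Kesten} showed that the mass within radius $r$ is at least $cr^{d-1}$ for arbitrarily large $r$. We know of no theorem that gives the dimension of the finite-density aggregate at small or moderate $\rho$.

We determine this dimension for every $\rho>0$ and every $d\ge2$. Let $M(r)$ be the mass of the final aggregate within distance $r$ of the seed, and let $\omega_d$ be the volume of the unit ball. We prove that, almost surely,
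\begin{equation}\label{eq:main}
\liminf_{r\to\infty}\frac{M(r)}{\omega_dr^d}\ge c\rho^{d/2},
\qquad
\limsup_{r\to\infty}\frac{M(r)}{\omega_dr^d}\ge\rho,
\end{equation}
where $c>0$ depends only on $d$. The finite-size versions are uniform in the size of the torus, and they force the fitted mass-radius slope to converge to $d$. No information on the shape of the aggregate or on the value of $D_f$ is needed. The argument uses the fact that no free walker ever stands on the seed, so that the deposit must cancel the whole diffusion field of the initial gas at that point.

The ingredients have a history. Our sum rule is a particle version of the Green function integral equation of solidification theory~\cite{Langer}, evaluated at the seed, and is akin to Richardson's conserved moments~\cite{Richardson}. Harmonic test functions have been summed over particles for internal DLA~\cite{JLS} and for Witten--Sander DLA~\cite{DJ}. Test functions along absorbed paths also appear in the scaling limits of the finite-density model~\cite{NSZ}. The occupation time in our cone argument is the odometer familiar from~\cite{LP}.

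\section{Methods}
\subsection{Model Description}

Let $V$ be either $\Z^d$ or the torus $(\Z/N\Z)^d$, with $d\ge2$. We write $|x|$ for the Euclidean distance from $x$ to the seed $0$, and $B_r=\{x:|x|<r\}$. On the torus we consider radii $r\le N/2-2$, so that balls do not wrap around. The constants $c,C>0$ may change from line to line and depend only on $d$ unless stated otherwise.

Initially, each site other than $0$ holds a walker independently with probability $\rho\in(0,1)$. On the torus we also allow a fixed number $N_w=\rho(N^d-1)\ge1$ of walkers, placed on uniformly chosen distinct sites other than $0$. Let $\zeta$ be the indicator function of the initial positions.

The walkers move with exclusion, which we construct by stirring. Each edge $\{x,y\}$ carries an independent Poisson clock $\Pi_{xy}$ of rate one, and each ring exchanges the contents of $x$ and $y$. These exchanges carry the initial position of walker $i$ along a path $X_i(t)$, defined for all $t\ge0$. Distinct paths occupy distinct sites, and each path is a simple random walk with generator
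\[
Lf(x)=\sum_{y\sim x}\bigl(f(y)-f(x)\bigr).
\]
Walker $i$ follows its path until its attachment time $T_i\in[0,\infty]$ and then rests forever at a site $Y_i$. For $T_i<\infty$ we put $Z_i=X_i(T_i)$. Sums involving $Y_i$ or $Z_i$ run only over such $i$. The aggregate is
\[
\A_t=\{0\}\cup\{Y_i:T_i\le t\},\qquad \A=\bigcup_{t\ge0}\A_t.
\]
We assume only the following about the sticking rule.
\begin{itemize}
\item[(A1)] There is a right-continuous filtration $(\F_t)$ with respect to which the clocks are Poisson processes, $\zeta$ is $\F_0$-measurable, each $T_i$ is a stopping time, and $Y_i$ is $\F_{T_i}$-measurable.
\item[(A2)] The sites $Y_i$ are distinct and different from $0$, and $Y_i$ equals or neighbours $Z_i$.
\item[(A3)] $X_i(t)\notin\A_t$ whenever $t<T_i$.
\item[(A4)] $\A_t$ is connected for every $t$.
\end{itemize}
By (A2), at most $2d+1$ of the $Z_i$ coincide.

Both standard rules satisfy these assumptions. Under the \emph{contact rule} of~\cite{Herho}, a walker freezes as soon as it neighbours the aggregate, and $Y_i=Z_i$. Under the \emph{jump rule} of~\cite{SS}, a walker freezes when its path steps onto the aggregate, and $Y_i$ is the site it stepped from. On the torus both rules give finite Markov chains. On $\Z^d$ the jump rule is the process of~\cite{SS}, and our results cover the contact rule whenever it is well defined. We never need $\A_t$ to be finite.

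\subsection{Analytical Implementation}

Let $\eta_t(x)=1$ if $x=X_i(t)$ for some $i$ with $T_i\ge t$, and $\eta_t(x)=0$ otherwise. Then $\eta_0=\zeta$. By (A3), $\eta_t$ vanishes on $\A_t$ for all but countably many $t$. We write $\ip{f}{g}=\sum_xf(x)g(x)$.

\begin{lemma}\label{lem:mart}
Let $\tau$ be a bounded stopping time and let $t>0$. Let $\phi_s(x)$, $0\le s\le t$, be $\F_\tau$-measurable and continuously differentiable in $s$, with $|\phi_s|$ and $|\partial_s\phi_s|$ bounded by a fixed summable function of $x$. Then
\begin{equation}\label{eq:mart}
\sum_{\tau\le T_i<\tau+t}\phi_{T_i-\tau}(Z_i)+\ip{\eta_{\tau+t}}{\phi_t}
=\ip{\eta_\tau}{\phi_0}+\int_0^t\ip{\eta_{\tau+s}}{(\partial_s+L)\phi_s}\,ds+W_t.
\end{equation}
Here $W$ is an $(\F_{\tau+s})$-martingale with $W_0=0$, its jumps are at most $\sup_{s,\,x\sim y}|\phi_s(y)-\phi_s(x)|$ in size, and its predictable quadratic variation is
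\begin{equation}\label{eq:qv}
\langle W\rangle_t=\int_0^t\sum_{\{x,y\}}\bigl(\eta_{\tau+s}(x)-\eta_{\tau+s}(y)\bigr)^2\bigl(\phi_s(y)-\phi_s(x)\bigr)^2\,ds,
\end{equation}
the sum being over edges.
\end{lemma}

\begin{proof}
Stop each walker with $T_i\ge\tau$ at time $T_i$, and sum $\phi$ over the stopped space-time positions. This sum starts at $\ip{\eta_\tau}{\phi_0}$, and after time $t$ it equals the left side of~\eqref{eq:mart}. Its continuous part has derivative $\ip{\eta_{\tau+s}}{\partial_s\phi_s}$ for almost every $s$.

Let $\tilde\eta_s(x)$ indicate that $X_i((\tau+s)-)=x$ for some $i$ with $T_i\ge\tau+s$. This process is predictable and agrees with $\eta_{\tau+s}(x)$ for almost every $s$. A ring of $\Pi_{xy}$ at time $\tau+s$ changes the sum by
\[
J_{xy}(s)=\bigl(\tilde\eta_s(x)-\tilde\eta_s(y)\bigr)\bigl(\phi_s(y)-\phi_s(x)\bigr),
\]
and $\sum_{\{x,y\}}J_{xy}(s)=\ip{\tilde\eta_s}{L\phi_s}$. Hence~\eqref{eq:mart} holds with
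$W_t=\sum_{\{x,y\}}\int_0^tJ_{xy}(s)\,(d\Pi_{xy}(\tau+s)-ds)$.
The series converges in $L^1$ by the summability assumption. Distinct clocks never ring together, which gives the jump bound and~\eqref{eq:qv}.
\end{proof}

We use Freedman's inequality in its continuous-time form~\cite{Freedman,vdG}. If a martingale starts at $0$, has jumps of size at most $b$, and satisfies $\langle W\rangle_t\le v$, then $\PP(|W_t|\ge a)\le2\exp\{-a^2/(2v+2ab)\}$.

For $\Omega\subset V$, let $p^\Omega_s(z,x)$ be the transition probability of the walk killed on leaving $\Omega$. We abbreviate $p^V_s(0,x)$ to $p_s(x)$.

\begin{lemma}[Sum rule]\label{lem:sum}
Let $\tau$ be a bounded stopping time, $\Omega$ a finite set, and $\nu$ an $\F_\tau$-measurable probability measure on $\A_\tau\cap\Omega$. Put
\[
g_s(x)=\sum_z\nu(z)\int_0^sp^\Omega_u(z,x)\,du,\qquad \Gamma=\max_xg_t(x).
\]
Then
\begin{equation}\label{eq:sum}
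\sum_{\tau\le T_i<\tau+t}g_{\tau+t-T_i}(Z_i)\ \ge\ \ip{\eta_\tau}{g_t}+W_t,
\qquad
\PP\bigl(|W_t|\ge a\mid\F_\tau\bigr)\le2\exp\Bigl\{-\frac{a^2}{2\Gamma(t+a)}\Bigr\}.
\end{equation}
The same holds for $\Omega=V$ and $\nu=\delta_0$, with equality in the first relation.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mart} to $\phi_s=g_{t-s}$, for which $\phi_t=0$. On $\Omega$ we have $Lg_s=\partial_sg_s-\nu$, so $(\partial_s+L)\phi_s=-\nu$. Off $\Omega$ we have $\phi_s=0$ and $L\phi_s\ge0$. Since $\eta_{\tau+s}$ vanishes on the support of $\nu$ for almost every $s$, the integral in~\eqref{eq:mart} is nonnegative, and it is zero when $\Omega=V$.

The jumps of $W$ are at most $\Gamma$. For $s\le t$, summation by parts gives
\[
\sum_{\{x,y\}}\bigl(g_s(y)-g_s(x)\bigr)^2=-\ip{g_s}{Lg_s}=\ip{g_s}{\nu-\partial_sg_s}\le\Gamma,
\]
because $\partial_sg_s\ge0$. Thus $\langle W\rangle_t\le\Gamma t$, and Freedman's inequality applies. On $\Z^d$, the summability needed for $\Omega=V$ holds because $\sup_{s\le t}p_s(x)$ is at most the probability of making at least $|x|$ jumps by time $t$.
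\end{proof}

For $\Omega=V$, $\nu=\delta_0$ and $\tau=0$ we have $\sum_xg_t(x)=t$. Taking expectations gives the exact identity
\begin{equation}\label{eq:exact}
\EE\sum_{T_i<t}g_{t-T_i}(Z_i)=\rho\,\bigl(t-g_t(0)\bigr),
\end{equation}
whatever the concentration, the lattice size and the sticking rule.

The initial gas is controlled by Bernstein's inequality. For a deterministic summable $f$ with $0\le f\le\Gamma$,
\begin{equation}\label{eq:init}
\PP\Bigl(\Bigl|\ip{\zeta}{f}-\rho\sum_{x\ne0}f(x)\Bigr|\ge a\Bigr)
\le2\exp\Bigl\{-\frac{a^2}{2\Gamma\,(\rho\sum_xf(x)+a)}\Bigr\}.
\end{equation}
This also holds for fixed $N_w$, because sampling without replacement has smaller exponential moments than sampling with replacement~\cite[Theorem~4]{Hoeffding}.

\subsection{Mass-Radius Analysis}

We measure mass around the seed and do not count the seed itself. Define
\[
M_t(r)=\#\{i:T_i\le t,\ |Y_i|<r\},\qquad
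m_t(r)=\frac{M_t(r)}{\omega_dr^d},\qquad
\bar m_t(r)=\frac2{r^2}\int_0^rm_t(s)\,s\,ds.
\]
The subscript is dropped for the final aggregate $\A$. Thus $m_t(r)$ is the density in $B_r$, and $\bar m_t(r)$ is an average of the densities in smaller balls. Counting sites gives $m_t(r)\le C_0$ for a constant $C_0\ge1$. For radii $3\le R_1<\dots<R_n$ equally spaced on a logarithmic scale, $\hat D_f$ denotes the least squares slope of $\log M(R_k)$ against $\log R_k$. This is the estimator of~\cite{Herho}, centred at the seed instead of the centroid.

The link between these quantities and the sum rule is the Green function $G_r(z,x)=\int_0^\infty p_s^{B_r}(z,x)\,ds$. Put
\[
\Psi_r(s)=\frac1{d\omega_d}\int_s^rv^{1-d}\,dv\quad(s<r),\qquad \Psi_r(s)=0\quad(s\ge r).
\]
For $r\ge2$ and $0<|x|<r$,
\begin{equation}\label{eq:green}
G_r(0,x)=\Psi_r(|x|)+O(|x|^{1-d}),\qquad G_r(0,x)\le G_r(0,0)\le C\log r.
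\end{equation}
See~\cite[Propositions~1.5.9 and~1.6.7, Theorem~1.6.6]{Lawler}; our Green function is the discrete-time one divided by $2d$. Exchanging sum and integral gives
\begin{equation}\label{eq:fubini}
\sum_{T_i\le t}\Psi_r(|Y_i|)=\int_0^r\frac{M_t(s)}{d\omega_ds^{d-1}}\,ds=\frac{r^2}{2d}\,\bar m_t(r).
\end{equation}

Let $\sigma$ be the exit time of a walk $X$ from $B_r$. Since $|X(s)|^2-2ds$ is a martingale, $\EE_0\sigma\ge r^2/2d$ and $\max_x\EE_x\sigma\le(r+1)^2/2d$. The Markov property gives $\EE_0\sigma^2\le2(\max_x\EE_x\sigma)^2$. As $(\sigma-t)_+\le\sigma^2/4t$, it follows that for $r\ge2$
\begin{equation}\label{eq:exit}
\EE_0\min(\sigma,t)\ge\frac{r^2}{2d}\Bigl(1-\frac{r^2}t\Bigr).
\end{equation}

We also use the standard bound $p_s(x)\le C(1+s)^{-d/2}+CN^{-d}$, whose last term is absent on $\Z^d$. Finally, the local central limit theorem on $\Z^d$~\cite[Chapter~2]{LL} says that $p_s(x)-(4\pi s)^{-d/2}e^{-|x|^2/4s}$ is $o(s^{-d/2})$ uniformly in $x$. By tightness this difference also tends to zero in $\ell^1$.

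\section{Results and Discussion}

The first result says that the deposit is, on radial average, at least as dense as the gas that fed it.

\begin{theorem}\label{thm:mass}
Let $0<\varepsilon<1$, $r\ge C/(\varepsilon\rho)$ and $t=4r^2/\varepsilon$. With probability at least $1-4\exp\{-c\varepsilon^3\rho^2r^2/\log r\}$,
\begin{equation}\label{eq:avg}
\bar m_t(r)\ge(1-\varepsilon)\rho.
\end{equation}
For $\varepsilon=1/2$, this inequality implies $m_{8r^2}(r)\ge c\rho^{d/2}$ if $d\ge3$, and $m_{8r^2}(r)\ge c\rho/\log(e/\rho)$ if $d=2$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:sum} with $\tau=0$, $\Omega=B_r$ and $\nu=\delta_0$. Then $g_s\le G_r(0,\cdot)$ and $\Gamma\le C\log r$.

Only walkers with $Z_i\in B_r$ contribute to the left side of~\eqref{eq:sum}, and their sites $Y_i$ are distinct points of $B_{r+1}$. Those with $|Y_i|<3$ contribute at most $C\log r$ in total. For the others, \eqref{eq:green} and (A2) give $G_r(0,Z_i)\le\Psi_r(|Y_i|)+C|Y_i|^{1-d}$. The sum of $|x|^{1-d}$ over $B_{r+1}\setminus\{0\}$ is at most $Cr$. Hence, by~\eqref{eq:fubini},
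\[
\frac{r^2}{2d}\,\bar m_t(r)+Cr\ \ge\ \ip{\zeta}{g_t}+W_t.
\]

Put $a=\varepsilon\rho r^2/8d$. Since $\sum_xg_t(x)=\EE_0\min(\sigma,t)$, the bound~\eqref{eq:exit} shows that $\ip{\zeta}{g_t}$ has mean at least $\rho r^2/2d-a-C\log r$. By~\eqref{eq:init} and~\eqref{eq:sum}, each of $\ip{\zeta}{g_t}$ and $W_t$ lies within $a$ of its mean, except with probability at most
\[
2\exp\{-a^2/(2\Gamma(t+a))\}\le2\exp\{-c\varepsilon^3\rho^2r^2/\log r\}.
\]
The condition on $r$ makes the errors $Cr+C\log r$ at most $a$. So $(r^2/2d)\,\bar m_t(r)\ge\rho r^2/2d-4a$, which is~\eqref{eq:avg}.

For the last assertion let $\delta=(\rho/4C_0)^{1/2}$. Use $m_t(s)\le C_0$ for $s\le\delta r$, and $m_t(s)\le m_t(r)(r/s)^d$ for $\delta r<s\le r$. This gives
\[
\frac\rho2\le\bar m_t(r)\le\frac\rho4+2\,m_t(r)\int_\delta^1v^{1-d}\,dv.
\]
The integral is at most $\delta^{2-d}$ if $d\ge3$, and equals $\log(1/\delta)$ if $d=2$.
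\end{proof}

In the plane, the logarithmic loss comes from the singularity of the Green function at the seed. We remove it by spreading the source $\nu$ along an arm of the aggregate. The resulting linear dependence on $\rho$ is the best possible, since the whole torus holds only about $\rho N^2$ walkers.

\begin{theorem}\label{thm:plane}
Let $d=2$. There are absolute constants $c,C>0$ such that, for all $\rho$, all $r\ge2$ and $t=Cr^2\log r$,
\[
\PP\bigl(M_t(r)<c\rho r^2\bigr)\le Cr^4e^{-c\rho^2r^2}.
\]
\end{theorem}

\begin{proof}
We may assume that $r$ exceeds any absolute constant, and it suffices to prove the bound with $M_t(r+1)$ in place of $M_t(r)$. Let $t_1=r^2\log r$ and
\[
F=\{M_{t_1+Kr^2}(r+1)\le\delta\rho r^2\},
\]
where the absolute constants $K$ and $\delta$ are chosen below. Let $\tau_0$ be the first time at which the aggregate meets the finite shell $B_{r/4+1}\setminus B_{r/4}$, and let $\tau=\min(\tau_0,t_1)$. By (A4), $\A_s\subset B_{r/4}$ for $s<\tau_0$.

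\emph{Step 1: an arm forms.} Apply Lemma~\ref{lem:sum} from time $0$ with $\Omega=V$, $\nu=\delta_0$ and duration $t_1$. The bound on $p_s$, together with $N\ge2r$ on the torus, gives $\Gamma\le C_1\log r$. On $F\cap\{\tau_0>t_1\}$, at most $\delta\rho r^2$ walkers have attached by time $t_1$. The left side of~\eqref{eq:sum} is then at most $\delta C_1\rho t_1\le\rho t_1/4$, provided $\delta\le1/(4C_1)$. The right side has mean at least $3\rho t_1/4$, by~\eqref{eq:exact}. So one of its two terms deviates from its mean by at least $\rho t_1/4$. By~\eqref{eq:sum} and~\eqref{eq:init},
\[
\PP(F,\ \tau_0>t_1)\le4e^{-c\rho^2r^2}.
\]

\emph{Step 2: walkers remain near the arm.} Condition on all the clocks, which are independent of $\zeta$. The initial sites that stirring carries into $B_{r/4}$ at time $s$ form a set of size $|B_{r/4}|$. This set changes only when an edge leaving $B_{r/4}$ rings, and the expected number of such rings up to time $t_1$ is at most $Crt_1$. Apply~\eqref{eq:init} to the indicator of each of the successive sets. We obtain an absolute $c_1>0$ and an event $H$, with $\PP(H^c)\le Crt_1e^{-c\rho r^2}$, on which at least $c_1\rho r^2$ of the paths $X_i$ lie in $B_{r/4}$ at every time $s\le t_1$.

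On $F$, at most $\delta\rho r^2$ walkers have $T_i<\tau$, because all of them are deposited in $B_{r/4}$. If $\delta\le c_1/2$, then
\begin{equation}\label{eq:supply}
\sum_{x\in B_{r/4}}\eta_\tau(x)\ge c_1\rho r^2/2\qquad\text{on }F\cap H.
\end{equation}

\emph{Step 3: the arm collects them.} Work on $\{\tau_0\le t_1\}\in\F_\tau$, and put $n=\lfloor r/4\rfloor$. By (A4), for each $k=0,\dots,n-1$ we can pick, by a fixed rule, a site $z_k\in\A_\tau$ with $k\le|z_k|<k+1$. Let $\nu$ be uniform on these sites, let $\Omega=B_r$, and put $h(x)=\sum_z\nu(z)G_r(z,x)$.

For $x\in B_r$, domain monotonicity on $\Z^2$ and~\eqref{eq:green} give
\[
G_r(z_k,x)\le G_{2r}(0,x-z_k)\le C\log\frac{4r}{1+|x-z_k|}\le C\log\frac{4r}{\max(1,\,||x|-k|)}.
\]
Each integer $j\ge0$ is the integer part of $||x|-k|$ for at most two values of $k$. Therefore
\[
h(x)\le\frac Cn\sum_{j=0}^{n-1}\log\frac{4r}{\max(1,j)}\le C_2.
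\]
For $x,z\in B_{r/4}$ we have $|x-z|<r/2$, so~\eqref{eq:green} gives $G_r(z,x)\ge G_{3r/4}(0,x-z)\ge c_2>0$ for large $r$. Thus $h\ge c_2$ on $B_{r/4}$. The constants $C_2$ and $c_2$ are absolute. Moreover,
\[
h(x)-g_s(x)=\sum_yp_s^{B_r}(x,y)h(y)\le C_2\,\PP_x(\sigma>s)\le\frac{C_2(r+1)^2}{4s}.
\]
Choose $K$ so that this is at most $c_2/2$ for $s=Kr^2$. Then $g_{Kr^2}\le C_2$ everywhere, and $g_{Kr^2}\ge c_2/2$ on $B_{r/4}$.

Now apply Lemma~\ref{lem:sum} at time $\tau$ with duration $Kr^2$. Every contributing walker is deposited in $B_{r+1}$ by time $t_1+Kr^2$. On $F\cap H\cap\{\tau_0\le t_1\}$, \eqref{eq:supply} therefore gives
\[
C_2\delta\rho r^2\ge c_1c_2\rho r^2/4+W_{Kr^2}.
\]
If also $\delta\le c_1c_2/(8C_2)$, this forces $|W_{Kr^2}|\ge c_1c_2\rho r^2/8$. Since $\Gamma\le C_2$, that has probability at most $2e^{-c\rho^2r^2}$. Adding the three error probabilities completes the proof.
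\end{proof}

These two theorems settle the mass-radius dimension, both in infinite volume and as it is fitted on a torus.

\begin{corollary}\label{cor:dim}
\textup{(a)} On $\Z^d$, almost surely, $\liminf_{r\to\infty}\bar m(r)\ge\rho$ and~\eqref{eq:main} holds. In particular $\log M(r)/\log r\to d$.

\textup{(b)} On the torus with $N_w$ walkers, let $0<\gamma<1/2$. With probability at least $1-\gamma$, simultaneously for all choices of the radii $R_k$,
\begin{equation}\label{eq:fit}
|\hat D_f-d|\le C\,\frac{\log(1/(\rho\gamma))}{\log(R_n/R_1)}.
\end{equation}

\textup{(c)} On $\Z^d$, fix $K,\varepsilon>0$ and $D\in(d-1,d)$, and put
\[
\xi=\Bigl(\frac{2K}{(D-d+2)\,\omega_d\,\rho}\Bigr)^{1/(d-D)}.
\]
With probability tending to one as $\rho\to0$, the bound $M(s)\le Ks^D$ fails for some $s\le(1+\varepsilon)\xi$.
\end{corollary}

\begin{proof}
(a) The error probabilities in Theorems~\ref{thm:mass} and~\ref{thm:plane} are summable over integer $r$. Apply the Borel--Cantelli lemma, taking $\varepsilon=1/2,1/3,\dots$ in Theorem~\ref{thm:mass}. The bounds extend to real $r$ because $M(r)$ and $r^2\bar m(r)$ are nondecreasing. Since $\bar m$ is an average of the bounded function $m$, we have $\limsup m\ge\liminf\bar m$.

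(b) Let $r_1=C_3(\rho\gamma)^{-2}$. For an integer radius $k\ge r_1$, the bound $M(k)\ge c\rho^{d/2}k^d$ fails with probability at most
\[
Ck^4\exp\{-c\rho^2k^2/\log k\}\le Ck^4\exp\{-cC_3\sqrt k\}.
\]
For a large constant $C_3$, these probabilities sum to at most $\gamma$. For $3\le r\le r_1+1$ we use $M(r)\ge1$. This holds by (A3) and (A4), since every path on the torus eventually visits $0$.

So, with probability at least $1-\gamma$, the function $b(r)=\log M(r)-d\log r$ stays in an interval of length $\ell\le C\log(1/(\rho\gamma))$ for all $3\le r\le N/2-2$. The difference $\hat D_f-d$ is the regression slope of $b(R_k)$ against $\log R_k$. By the Cauchy--Schwarz inequality, its modulus is at most the ratio of their standard deviations. The first of these is at most $\ell/2$, and the second is at least $\log(R_n/R_1)/\sqrt{12}$.

(c) If $M(s)\le Ks^D$ for all $s\le r=(1+\varepsilon)\xi$, then integration gives $\bar m(r)\le\rho\,(1+\varepsilon)^{D-d}$. Since $d-D<1$, we have $\rho^2r^2/\log r\to\infty$ as $\rho\to0$. Theorem~\ref{thm:mass} shows that this event has vanishing probability.
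\end{proof}

The upper fitting radius in~\cite{Herho} is a fixed multiple of the smaller of $N/2$ and the radius of gyration. Any $N_w$ distinct sites have radius of gyration at least $cN_w^{1/d}$ once $N_w\ge2$. With $R_1$ fixed, \eqref{eq:fit} therefore gives $\hat D_f\to d$ in probability as $N\to\infty$, for fixed $\rho$ and even for $\rho=N^{-o(1)}$. In the plane the limit is $2$ at $\rho=0.038$ just as at $\rho=0.095$. Slopes such as $1.71$ or $1.87$ can occur in this model only over a limited range of scales. Part (c) bounds that range by the crossover length proposed in~\cite{WM,US}.

The other diagnostics of~\cite{Herho} follow suit. Suppose that $\A$ fills a fraction $\mu$ of a cube of side $R$ centred at the seed, and cut the cube into boxes of side $a$. No box carries more than a fraction $(a/R)^d/\mu$ of the mass. Hence every R\'enyi entropy of order $q\ge0$ lies between $\log_2(\mu(R/a)^d)$ and $\log_2(R/a)^d$. The lacunarity, which is the variance of the box masses divided by their squared mean, is at most $1/\mu-1$. By Corollary~\ref{cor:dim}(a), $\mu$ stays bounded away from zero as $R\to\infty$. So all generalized dimensions of order $q\ge0$ equal $d$.

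The mass cannot all sit on one side of the seed. In the plane, the next theorem covers every sector wider than a right angle.

\begin{theorem}\label{thm:cone}
Let $V=\Z^d$ and $\theta_0>\arccos(1/\sqrt d)$. There is $c_0=c_0(d,\rho,\theta_0)>0$ such that almost surely, for every circular cone $\mathcal C$ with apex $0$ and half-angle $\theta_0$,
\[
\liminf_{r\to\infty}r^{-d}\,|\A\cap\mathcal C\cap B_r|\ge c_0.
\]
\end{theorem}

\begin{proof}
There is a finite family of cones of slightly smaller half-angle such that every $\mathcal C$ contains one of them. So we may fix the axis, and we may also assume $\theta_0<\pi/2$. Constants in this proof may depend on $\theta_0$ and on the axis.

\emph{Step 1: occupation times.} Let $u(x)=\int_0^\infty\eta_s(x)\,ds$. We claim that
\begin{equation}\label{eq:odo}
\EE u(x)\le C|x|^2.
\end{equation}
Put $v_t(x)=\EE\int_0^t\eta_s(x)\,ds$, so that $v_t\ge0$ and $v_t(0)=0$. Lemma~\ref{lem:mart} with $\tau=0$ and $\phi_s=\delta_x$ gives
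\[
Lv_t(x)=\EE\,\#\{i:T_i<t,\ Z_i=x\}+\EE\eta_t(x)-\EE\zeta(x).
\]
Hence $|Lv_t|\le2d+2$. Fix $x\ne0$ and let $R=4|x|$. Let $w\ge0$ be the discrete harmonic function in $B_R$ with the same boundary values as $v_t$. The bound on the mean exit time gives $|v_t-w|\le CR^2$ in $B_R$, and so $w(0)\le CR^2$. The discrete Harnack inequality~\cite[Theorem~1.7.2]{Lawler} gives $w(x)\le Cw(0)$. Thus $v_t(x)\le C|x|^2$, and letting $t\to\infty$ proves~\eqref{eq:odo}.

\emph{Step 2: a test function.} Let $\theta(x)$ be the angle between $x$ and the axis. The function
\[
h_\alpha(\theta)={}_2F_1\bigl(-\alpha,\ \alpha+d-2;\ \tfrac{d-1}2;\ \sin^2\tfrac\theta2\bigr)
\]
solves $h''+(d-2)\cot\theta\,h'+\alpha(\alpha+d-2)h=0$ with $h(0)=1$. It defines a smooth function on the sphere minus the point $\theta=\pi$, and it is continuous in $\alpha$. In the plane it is $\cos\alpha\theta$.

We have $h_2(\theta)=(d\cos^2\theta-1)/(d-1)$, which is negative at $\theta_0$. So we can fix $\alpha\in(1,2)$ with $h_\alpha(\theta_0)<0$. Let $\theta_1<\theta_0$ be the first zero of $h_\alpha$. The differential equation shows that $h_\alpha$ decreases on $[0,\theta_1]$ and changes sign at $\theta_1$.

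Put $\beta=d+\alpha-2$, so that $d/2<\beta<d$. The function $f(x)=|x|^{-\beta}h_\alpha(\theta(x))$ is harmonic in the continuum sense on $\{x\ne0:\theta(x)<\pi\}$. Define
\[
\phi(x)=\bigl(f(x)-r^{-\beta}\bigr)_+\quad\text{if }x\ne0\text{ and }\theta(x)<\theta_1,\qquad \phi(x)=0\quad\text{otherwise}.
\]
This function is supported in $B_r$. Uniformly in large $r$, and for $y\sim x$, it satisfies
\begin{equation}\label{eq:phi}
\phi(x)\le C(1+|x|)^{-\beta},\qquad
|\phi(y)-\phi(x)|\le C(1+|x|)^{-\beta-1},\qquad
L\phi(x)\ge-C(1+|x|)^{-\beta-4}.
\end{equation}
Only the last bound needs comment. It is clear where $\phi(x)=0$, and for bounded $|x|$. At any other site, $\phi\ge f-r^{-\beta}$ at all neighbours of $x$, with equality at $x$. There $L\phi(x)\ge Lf(x)$, which is $O(|x|^{-\beta-4})$ by Taylor's theorem. Also, $\phi\ge r^{-\beta}$ on at least $cr^d$ sites, so $\sum_x\phi(x)\ge cr^{d-\beta}$.

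\emph{Step 3: counting the deposit.} Let $U=C\sum_xu(x)(1+|x|)^{-\beta-4}$, with $C$ as in~\eqref{eq:phi}. This variable does not depend on $r$, and it is almost surely finite by~\eqref{eq:odo}. Lemma~\ref{lem:mart} gives
\[
\sum_{T_i<t}\phi(Z_i)+\ip{\eta_t}{\phi}\ge\ip{\zeta}{\phi}-U+W_t.
\]
By~\eqref{eq:qv}, \eqref{eq:odo} and~\eqref{eq:phi}, both $\EE\langle W\rangle_\infty$ and the variance of $\ip{\zeta}{\phi}$ are at most $C\sum_x(1+|x|)^{-2\beta}$. This is finite and independent of $r$. In particular $W_t$ converges to a limit $W_\infty$. Since $\ip{u}{\phi}<\infty$, we have $\ip{\eta_t}{\phi}\to0$ along some sequence $t\to\infty$. Therefore $\sum_i\phi(Z_i)\ge\ip{\zeta}{\phi}-U+W_\infty$.

Chebyshev's inequality and the Borel--Cantelli lemma now show that, almost surely, for all large $r=2^k$,
\[
\sum_i\phi(Z_i)\ge c\rho r^{d-\beta}.
\]
The terms with $|Z_i|\le\delta r$ contribute at most $C(\delta r)^{d-\beta}$. Choose $\delta=\delta(\rho)$ so that this is at most half of the lower bound. Each remaining term is at most $(\delta r)^{-\beta}$. So at least $c\rho\delta^\beta r^d$ walkers have $\delta r<|Z_i|<r$ and $\theta(Z_i)<\theta_1$. For large $r$, their sites $Y_i$ lie in $\mathcal C\cap B_{r+1}$. Monotonicity in $r$ extends the bound to all large radii.
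\end{proof}

On the torus and on $\Z^2$ every walker is captured, since its path eventually visits the seed. Compactness extends this to the transient lattices.

\begin{proposition}\label{prop:capture}
On $\Z^d$ with $d\ge3$, almost surely $T_i<\infty$ for every $i$.
\end{proposition}

\begin{proof}
Label the walkers by their initial sites, and fix a site $i$. We work on the event that it is occupied, and put $E=\{T_i<\infty\}$. Let $H_r$ be the event that $m_{8r^2}(r)\ge c\rho^{d/2}$ and $|X_i(8r^2)|\le Kr$. By Theorem~\ref{thm:mass} and Chebyshev's inequality, $\limsup_r\PP(H_r^c)\le C/K^2$.

On $H_r$, for large $r$, the local central limit theorem gives
\[
\PP\bigl(X_i(9r^2)\in\A_{8r^2}\mid\F_{8r^2}\bigr)\ge c(K,\rho)>0.
\]
By (A3), $\PP(E\mid\F_{8r^2})$ obeys the same lower bound. By L\'evy's zero-one law, this conditional probability tends to zero on $E^c$. Hence $\PP(E^c\cap H_r)\to0$ and $\PP(E^c)\le C/K^2$. Let $K\to\infty$.
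\end{proof}

The last result identifies when the constant $\rho$ in Theorem~\ref{thm:mass} gives the exact mass law. Call a realization \emph{superdiffusive} if, for every $\varepsilon>0$,
\begin{equation}\label{eq:super}
\#\{i:|Y_i|<r,\ T_i>\varepsilon r^2\}=o(r^d)\qquad(r\to\infty).
\end{equation}

\begin{theorem}\label{thm:exact}
On $\Z^d$, almost surely, $M(r)\sim\rho\,\omega_dr^d$ if and only if the realization is superdiffusive.
\end{theorem}

\begin{proof}
Take $\Omega=\Z^d$, $\nu=\delta_0$ and $\tau=0$ in Lemma~\ref{lem:sum}, and let $S(t)=\sum_{T_i<t}g_{t-T_i}(Z_i)$. Here $\Gamma\le C\log t$ for $t\ge2$. Apply~\eqref{eq:sum} and~\eqref{eq:init} with $a=t^{2/3}$ at integer times. Since $S$ is nondecreasing, the Borel--Cantelli lemma gives $S(t)/t\to\rho$ almost surely. Define
\[
q(s)=\sum_ip_s(Z_i)\le2d+1,\qquad
\Delta(t)=\int_0^tq(s)\,ds-S(t)=\sum_i\int_{(t-T_i)_+}^tp_s(Z_i)\,ds.
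\]
We show that each of the two properties is equivalent to $\Delta(t)=o(t)$.

For $\varepsilon\le1/2$ and large $r$, each walker counted in~\eqref{eq:super} contributes at least $c\varepsilon r^{2-d}$ to $\Delta(r^2)$. So $\Delta(t)=o(t)$ implies~\eqref{eq:super}. Conversely, assume~\eqref{eq:super} and fix $\varepsilon$ and $K$. The walkers with $T_i\le\varepsilon t$ contribute at most $(2d+1)\varepsilon t$ to $\Delta(t)$, and so do the times $s\le\varepsilon t$. The walkers with $|Y_i|\ge K\sqrt t$ contribute at most $Ct/K^2$ for large $t$, by Chebyshev's inequality. There remain $o(t^{d/2})$ walkers, each contributing at most $Ct(\varepsilon t)^{-d/2}$. Letting $t\to\infty$, and then $\varepsilon\to0$ and $K\to\infty$, gives $\Delta(t)=o(t)$.

Next, (A2) and the $\ell^1$ local central limit theorem give $q(s)=f(s)+o(1)$, where
\[
f(s)=(4\pi s)^{-d/2}\sum_ie^{-|Y_i|^2/4s}.
\]
Thus $\Delta(t)=o(t)$ is equivalent to $t^{-1}\int_1^tf(s)\,ds\to\rho$. This is in turn equivalent to $f(s)\to\rho$. Indeed, $s^{d/2}f(s)$ is nondecreasing, so for $\kappa>1$ the value $f(t)$ lies between $\kappa^{-d/2}$ times the average of $f$ on $[t/\kappa,t]$ and $\kappa^{d/2}$ times its average on $[t,\kappa t]$.

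Finally, $f(s)\to\rho$ says that $\sum_ie^{-\lambda|Y_i|^2}\sim\rho(\pi/\lambda)^{d/2}$ as $\lambda\downarrow0$. By Karamata's Tauberian theorem~\cite[Section~XIII.5]{Feller}, this holds if and only if $M(r)\sim\rho\,\pi^{d/2}r^d/(d/2)!=\rho\,\omega_dr^d$.
\end{proof}

Four limits on these results should be stated. First, we do not prove~\eqref{eq:super}, so the existence of the limiting density remains open, as does the conjecture of linear growth at every $\rho$~\cite{SS,PWZ}. Second, we say nothing about the value $1.71$ for Witten--Sander DLA. Third, our dimension is that of the final aggregate. At a finite time $t$, Theorem~\ref{thm:mass} gives compactness out to radius of order $\sqrt t$ and does not describe arms reaching further. Fourth, we treat continuous-time exclusion dynamics, whereas the code of~\cite{Herho} uses discrete sweeps and re-injects old walkers to save time. We do not analyse those two devices.

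\section{Conclusion}

Aggregation from a lattice gas produces a deposit of positive density at every positive concentration, in every dimension $d\ge2$, under both standard sticking rules. The mass-radius dimension therefore does not vary with $\rho$, and there is no critical concentration separating fractal from compact deposits. What the concentration controls is the range over which a smaller exponent can be observed, and we have bounded that range by the length that scaling theory predicts. The main remaining question is whether growth is superdiffusive in the sense of~\eqref{eq:super}. By Theorem~\ref{thm:exact}, this is the same as asking whether the deposit has exactly the density of the gas.

\section*{Open Research}

No simulations were run and no data were generated. All numerical values are quoted from the cited literature or computed directly from its stated parameters.

\end{document}
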